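\documentclass[12pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*)}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SR}{SR}

\begin{document}

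\title[Borel classes and Scott sentences for linear isomorphism]{Borel classes and Scott sentences for linear isomorphism of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Analytic equivalence relations, Banach spaces, faithful Borel reducibility, linear isomorphism, Scott rank, Scott sentence}
\subjclass[2020]{03E15, 46B03, 03C75}

\begin{abstract}
We prove that every analytic equivalence relation is classwise Borel isomorphic to linear isomorphism on a Borel class of separable Banach spaces that is itself closed under linear isomorphism. Hence a single isomorphism class can have the complexity of any analytic set. There are isomorphism classes complete at every sufficiently high level of the Borel hierarchy, and there is a uniformly convex space for which the existence of a countable Scott sentence for linear isomorphism is independent of ZFC. The statement that every isomorphism class is Borel or complete analytic is equivalent to analytic determinacy.
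\end{abstract}

\maketitle

\section{Introduction}

A separable Banach space is described up to isometry by a sentence of continuous $\mathcal{L}_{\omega_1\omega}$~\cite{BYDNT}. For linear isomorphism, Hirvonen and Puljuj\"arvi~\cite{HP} constructed Ehrenfeucht--Fra\"iss\'e games and Scott sentences, but their sentences may be uncountable, and they asked whether the corresponding ranks can reach $\omega_1$. The underlying problem is to understand which spaces can be described up to isomorphism by a countable sentence, and how complicated the sentence has to be.

By the L\'opez-Escobar theorem of~\cite{BYDNT}, such a sentence of continuous $\mathcal{L}_{\omega_1\omega}$ exists exactly when the isomorphism class is Borel. In this form the problem goes back to Bossard~\cite{Bo}. The class is Borel for $\ell_p$, $1<p<\infty$~\cite{Go}, and for spaces determined by their pavings (see~\cite{CDDK}). These classes lie low in the Borel hierarchy. It is not Borel for $C[0,1]$, for $L_p$ with $1<p<\infty$, $p\neq2$, or for $c_0$ (see~\cite{Bo,Ku}). Ferenczi, Louveau and Rosendal~\cite{FLR} proved that every analytic equivalence relation is Borel reducible to isomorphism. A reduction, however, gives only lower bounds for the complexity of a class, since it provides no way of recognizing the spaces isomorphic to those in its range. We construct a reduction for which this is possible.

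\begin{theorem*}
Let $E$ be an analytic equivalence relation on $2^\omega$. There is a continuous assignment $y\mapsto X^y$ of separable superreflexive Banach spaces such that the following hold.
\begin{enumerate}
\item $X^y\cong X^z$ if and only if $y\mathrel{E}z$.
\item The class $\B$ of all separable Banach spaces isomorphic to some $X^y$ is Borel.
\item There is a Borel map $\psi\colon\B\to2^\omega$ with $Y\cong X^{\psi(Y)}$ for all $Y\in\B$.
\end{enumerate}
\end{theorem*}

In the terminology of~\cite{MR}, every analytic equivalence relation classwise Borel embeds into isomorphism. Such a statement does not follow formally from completeness: isomorphism of linear orders is complete for countable structures, but not faithfully so~\cite{Gao}. The closest earlier results we know concern bi-embeddability of countable structures~\cite{FM} and isometric embeddability of Banach spaces~\cite{CMM}. There the Borel class is only required to be closed under a finer relation, which is reducible to a Polish group action. Here it is closed under the complete analytic relation itself.

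It follows that isomorphism classes realize every Borel rank from some point on, and that the countable ranks given by the games of~\cite{HP} are unbounded. It also follows that having a Borel isomorphism class is not absolute between models of set theory. So ZFC proves no characterization of these spaces by a $\Sigma^1_2$ or $\Pi^1_2$ condition.

The proof has two parts. First we represent witnesses for $E$ by free unitaries, in such a way that a witness can be recovered from any bounded sequence of partial isomorphisms. This uses Haagerup's inequality~\cite{Haa}, the absence of projections in reduced free group algebras~\cite{PV}, and a profile decomposition in the spirit of concentration-compactness~\cite{Li}. The result is a family of Banach spaces with distinguished operators. Then we encode the operators in the norm, much as Corner~\cite{Co} encodes rings in abelian groups. For this we combine random vectors as used by Gluskin~\cite{Gl} with the trace method of Enflo and Davie~\cite{Da}.

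Section~\ref{S:prelim} contains preliminaries. Sections~\ref{S:paths} and~\ref{S:modules} carry out the first part of the proof, and section~\ref{S:spaces} the second. In section~\ref{S:borel} we prove the Main Theorem, and in section~\ref{S:scott} we derive the consequences for Scott ranks and Scott sentences.

\section{Codes and Approximation}\label{S:prelim}

Banach spaces are real and separable, and $\cong$ denotes linear isomorphism. The letter $C$ denotes constants, and $C_K$ constants depending only on $K$.

\subsection{Codes}

We code Banach spaces by seminorms on $c_{00}(\mathbb{Q})$. The codes form a Polish space~\cite{CDDK}, and $[X]$ denotes the set of codes of spaces isomorphic to $X$. A norming sequence of functionals can be attached to each code in a Borel way. An operator is coded by its matrix with respect to the distinguished vectors of the domain and these functionals on the target. If the target is reflexive, the operators of norm at most $K$ form a compact set, whose topology is the weak operator topology.

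We fix, and suppress, a real parameter in which all the fixed Borel sets and maps of the construction are $\Delta^1_1$. We use two facts of effective descriptive set theory~\cite[4D, 4F]{Mo}.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} A nonempty $\sigma$-compact $\Delta^1_1(x)$ set has a $\Delta^1_1(x)$ element.
\item\label{E2} If $P$ is $\Delta^1_1$, then $\{x\mid\exists w\in\Delta^1_1(x)\,P(x,w)\}$ is $\Pi^1_1$. On any $\Delta^1_1$ subset of this set, such a $w$ can be chosen as a $\Delta^1_1$ function of $x$.
\end{enumerate}
In particular, a nonempty compact $\Delta^1_1(x)$ set has a dense $\Delta^1_1(x)$ sequence.

\subsection{Weakly approximable operators}

Let $p=10^6$ and $\LL=L_p([0,1];L_{3/2}[0,1])$, and define $\kappa$ by $1/\kappa=2/3-1/p$. Note that $\kappa<2$. The space $\LL$ is a uniformly convex, $p$-concave lattice with an unconditional basis, and $L_p(\LL)\cong\ell_p(\LL)\cong\LL$. Ultrapowers of $\LL$ are bands in spaces $L_p(\mu;L_{3/2}(\mu'))$~\cite{HLR,HR}. Hence a separable space embeds into $\LL$ if and only if it is crudely finitely representable in $\LL$, which is a Borel condition.

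\begin{definition}
An operator is \emph{weakly approximable} if it is the limit of a sequence of finite rank operators in the weak operator topology.
\end{definition}

These operators form an operator ideal. By convexity, the approximating sequence may be taken to converge strongly.

\begin{lemma}\label{L:convex}
If $Y$ is reflexive and finite rank operators $R_k\colon Y\to Y'$ tend to $0$ in the weak operator topology, then some successive convex combinations of them tend to $0$ in norm.
\end{lemma}
\begin{proof}
The $R_k$ form a bounded, pointwise null sequence of continuous functions on the compact space $(B_Y,w)\times(B_{Y'^*},w^*)$. So they are weakly null, and Mazur's theorem applies.
\end{proof}

Let $(F_k)$ list, with infinite repetition, the spans of the finite subsets of a countable dense subset of $\LL$. Let $U\subseteq L_p(\LL)$ be the closed span of the spaces $r_k\otimes F_k$, where $r_k$ are the Rademacher functions. This is a variant of a construction of Schechtman~\cite{Sch}.

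The space $U$ has an unconditional finite-dimensional decomposition. By a small perturbation, every subspace of $\LL$ with such a decomposition is isomorphic to the span of a subsequence of the $r_k\otimes F_k$, which is complemented in $U$. This applies to $\ell_p(U)$. So Pe\l czy\'nski's decomposition method gives $U\cong\ell_p(U)$, and $U\oplus Z\cong U$ whenever $Z$ is complemented in $U$.

\begin{lemma}\label{L:stable}
Let $X$ and $Y$ embed into $\LL$, and let $S\colon X\to Y$ and $T\colon Y\to X$ be such that $1-TS$ and $1-ST$ are weakly approximable. Then $X\oplus U\cong Y\oplus U$.
\end{lemma}
\begin{proof}
We first show, by a blocking argument as in~\cite{GK}, that a weakly approximable operator $R$ on $Y\subseteq\LL$ factors through $U$. Let $R_k\to R$ strongly, with $R_k$ of finite rank, and let $Q_k$ be the basis projections of $\LL$. By Lemma~\ref{L:convex}, after passing to the same successive convex combinations in both sequences, we have $\norm{Q_kR-R_k}\leq8^{-k}$. Put $Q_0=R_0=0$, $\Delta_k=Q_k-Q_{k-1}$ and $D_k=R_k-R_{k-1}$. Define $A_k\colon Y\to\LL\oplus\ell_p(\LL)$ by
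\[
A_ky=\bigl(\Delta_kRy,\ 2^ke_k\otimes(D_k-\Delta_kR)y\bigr).
\]
For even $k$, the $\Delta_k$ are disjointly supported diagonal operators with entries in $[0,1]$. So the ranges of these $A_k$ form an unconditional decomposition of a space $Z$, and their sum is a bounded operator $Y\to Z$. The bounded map $(x,(x_k))\mapsto x+\sum2^{-k}x_k$ sends $A_ky$ to $D_ky$, and hence sends $Z$ into $Y$. Thus $\sum_{k\text{ even}}D_k$ factors through $U$. So does the sum over odd $k$, and so does $R$.

Now write $1-TS=BA$ with $A\colon X\to U$ and $B\colon U\to X$. The map $(S,A)\colon X\to Y\oplus U$ has the left inverse $(y,u)\mapsto Ty+Bu$. The complementary projection has entries $1-ST$, $-SB$, $-AT$ and $1-AB$, all of which factor through $U$. So $Y\oplus U\cong X\oplus Z'$ with $Z'$ complemented in $U$. Adding $U$ to both sides finishes the proof.
\end{proof}

\section{Paths}\label{S:paths}

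\subsection{Free words}

Fix an analytic equivalence relation $E$ on $2^\omega$. Choose a closed set $Z\subseteq2^\omega\times2^\omega\times\omega^\omega$ that projects onto $E$ and is symmetric in the first two coordinates. By a computable coding, read each $w\in\omega^\omega$ as a tuple $(k,l,y_1,\dots,y_{l-1},w_1,\dots,w_l)$, where $k,l<\omega$, $y_i\in2^\omega$ and $w_i\in\omega^\omega$. Call $\theta=(y,z,w)$ an \emph{edge from $y$ to $z$} if $(y_{i-1},y_i,w_i)\in Z$ for $1\leq i\leq l$, where $y_0=y$ and $y_l=z$. For $l=0$ this means $y=z$.

The edges are the branches of a pruned tree $\T$, with levels $\T_n$. There is an edge from $y$ to $z$ if and only if $y\mathrel{E}z$. From a finite walk from $y$ to $z$ along edges, traversed in either direction, one computes infinitely many edges from $y$ to $z$ by varying $k$. For the empty walk, their third coordinates do not depend on $y$.

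Let $\Gamma$ be the free product of an infinite cyclic group $\langle u_\emptyset\rangle$ and groups $\langle s_t\rangle$ of order two, $t\in\T\setminus\{\emptyset\}$. If $t'$ is a child of $t$, put $u_{t'}=u_ts_{t'}$. In a reduced word in the elements $u_{t'}$, $t'\in\T_{n+1}$, no $s_{t'}$ cancels. So, by induction, the group $\Gamma_{\geq n}=\langle u_t\mid|t|\geq n\rangle$ is the free product of the infinite cyclic groups $\langle u_t\rangle$, $t\in\T_n$, and the groups $\langle s_t\rangle$, $|t|>n$.

The \emph{letters of stage $n$} are $u_t^{\pm1}$ for $t\in\T_n$ and $s_t$ for $t\in\T_{n+1}$. We call $t$ the \emph{index} of the letter. Let $\Gamma_n$ be the group these letters generate. Then $\Gamma_n\cap\Gamma_{n+1}$ is the free group on the $u_t$, $t\in\T_{n+1}$.

For $t=(\alpha,\beta,w)\in\T_n$, we say that $u_t$ leads from $\alpha$ to $\beta$, that $u_t^{-1}$ leads from $\beta$ to $\alpha$, and that $s_{t'}$ leads from $\beta$ to $\beta$ for each child $t'$ of $t$. Let $\Pi_n(y,z)$ be the set of elements of $\Gamma_n$ whose reduced word is a path from $y|n$ to $z|n$. Then $\Pi_n(x,y)\Pi_n(y,z)\subseteq\Pi_n(x,z)$ and $\Pi_n(y,z)^{-1}=\Pi_n(z,y)$.

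For $a\colon\Gamma_n\to\mathbb{C}$, let
\[
|a|_s=\Bigl(\sum_\gamma(1+|\gamma|)^{2s}|a(\gamma)|^2\Bigr)^{1/2},
\]
where $|\gamma|$ is the word length at stage $n$. Products of functions are convolutions, and $\norm{a}$ is the norm of left convolution by $a$ on $\ell_2(\Gamma)$. Haagerup's inequality~\cite{Haa}, whose proof uses only that the Cayley graph is a tree, says that $\norm a\leq C|a|_2$ with an absolute constant. Hence
\begin{equation}\label{eq:RD}
|a|_0\leq\norm a\leq C|a|_2\leq C|a|_3^{2/3}|a|_0^{1/3},\qquad|ab|_3\leq C(|a|_3|b|_2+|a|_2|b|_3).
\end{equation}

For $t\in\T$, let $V_{n,t}$ be the coordinate projection of $\ell_2(\Gamma)$ onto the subgroup generated by the letters of stage $n$ whose index is not $t$. Put
\[
d_t(a)=|a-V_{n,t}a|_0,\qquad o_t(a)=\norm{[a,V_{n,t}]}.
\]
Applying the commutator to the unit vector at the identity gives $d_t\leq o_t$. Restriction to a subgroup is a conditional expectation, so $d_t(ab)\leq d_t(a)\norm b+\norm ad_t(b)$. Also $o_t(a)=0$ if no word in the support of $a$ uses the index $t$.

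A \emph{time} is a pair $\nu=(n,i)$ with $0\leq i<n$. We order times lexicographically and identify them with natural numbers. In this section and the next, $n$ denotes the first coordinate, or \emph{stage}, of $\nu$.

\begin{definition}
Let $\A(y,z)$ be the space of sequences $a=(a_\nu)$, with $a_\nu$ supported on $\Pi_n(y,z)$, for which
\[
[a]=\sup_\nu|a_\nu|_3+\sup_\nu n\norm{a_\nu-a_{\nu+1}}+\sup_S\Bigl(\sum_{t\in S}\sup_\nu o_t(a_\nu)^\kappa\Bigr)^{1/\kappa}
\]
is finite. Here $S$ ranges over the finite antichains of $\T$.
\end{definition}

Termwise convolution maps $\A(x,y)\times\A(y,z)$ into $\A(x,z)$.

\begin{lemma}\label{L:inverse}
Suppose that $a$ is supported on $\Pi_n(y,z)$, that $|a|_3\leq K$, and that $a$ is bounded below by $1/K$ on $\ell_2(\Gamma)$. Then $a$ has an inverse supported on $\Pi_n(z,y)$, with $|a^{-1}|_3\leq C_K$ and $o_t(a^{-1})\leq K^2o_t(a)$. Consequently, an element of $\A(y,z)$ whose terms are uniformly bounded below has an inverse in $\A(z,y)$.
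\end{lemma}
\begin{proof}
As the group von Neumann algebra is finite, $a$ is invertible. Let $b=1-a^*a/\norm a^2$. Then $|b|_3\leq C_K$ and $\norm b\leq\vartheta<1$, where $\vartheta$ depends only on $K$. By~\eqref{eq:RD}, $|x^2|_3\leq C|x|_3^{5/3}\norm x^{1/3}$. So the numbers $\lambda_k=2^{-k}\log|b^{2^k}|_3$ satisfy
\[
\lambda_{k+1}\leq\tfrac56\lambda_k+\tfrac16\log\vartheta+2^{-k}C.
\]
Hence $|b^{2^k}|_3\to0$ at a rate depending only on $K$, and $\sum_j|b^j|_3\leq C_K$. Now use $a^{-1}=\norm a^{-2}\sum_jb^ja^*$. The other claims follow from $[a^{-1},V]=-a^{-1}[a,V]a^{-1}$ and $a^{-1}-a'^{-1}=a^{-1}(a'-a)a'^{-1}$.
\end{proof}

\begin{definition}
A family $\mathcal F$ of functions, each given on some $\Gamma_n$, is \emph{$K$-tame} if $|a|_3\leq K$ for all $a\in\mathcal F$, and $\sum_{t\in S}\sup_{a\in\mathcal F}d_t(a)^\kappa\leq K^\kappa$ for all antichains $S$.
\end{definition}

\begin{lemma}\label{L:chains}
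For all $K$ and $\varepsilon>0$ there are $L<\omega$ and a rational $\delta>0$ with the following property. If $\mathcal F$ is $K$-tame, then $J=\{t\mid d_t(a)>\delta\text{ for some }a\in\mathcal F\}$ is covered by $L$ edges, and every $a\in\mathcal F$ is within $\varepsilon$, in $|\cdot|_2$, of its restriction to the words of length at most $L$ with all indices in $J$.
\end{lemma}
\begin{proof}
Antichains in $J$ have at most $(K/\delta)^\kappa$ elements, so $J$ is a union of that many chains, and each chain lies on an edge. The indices of a stage form two antichains, so $\sum_{t\notin J}d_t(a)^2\leq2K^\kappa\delta^{2-\kappa}$. The discarded part $a'$ of $a$ therefore satisfies $|a'|_0^2\leq2K^\kappa\delta^{2-\kappa}+K^2L^{-6}$ and $|a'|_3\leq K$. Now apply~\eqref{eq:RD}.
\end{proof}

\begin{lemma}\label{L:reduction}
If $y\mathrel{E}z$, then $\A(y,z)$ has an invertible element. If some $a\in\A(y,z)$ satisfies $\limsup_\nu|a_\nu|_0>0$, then $y\mathrel{E}z$.
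\end{lemma}
\begin{proof}
Given an edge $\theta$ from $y$ to $z$, put
\[
a_{(n,i)}=u_{\theta|n}\Bigl(\frac{1+s}2+e^{\pi\sqrt{-1}\,i/n}\,\frac{1-s}2\Bigr),\qquad s=s_{\theta|n+1}.
\]
These unitaries move from $u_{\theta|n}$ to $u_{\theta|n+1}$ in steps of size at most $\pi/n$, and they use only indices on $\theta$. So $a$ is an invertible element of $\A(y,z)$.

Conversely, Lemma~\ref{L:chains} gives finitely many edges such that, for infinitely many $n$, some element of $\Pi_n(y,z)$ has all its indices on them. Take $n$ so large that distinct points among $y$, $z$ and the endpoints of these edges differ below $n$. We obtain a walk from $y$ to $z$ along edges.
\end{proof}

\subsection{Recovering a witness}

We say that a sequence \emph{escapes} if it eventually leaves every finite set. Call a sequence $(r_m)$ in $\Gamma_n$ \emph{admissible} if every $r_m$ is $1$ or the first letters of the $r_m$ escape. For fixed $\alpha$, the word $\alpha r_m$ is then reduced for large $m$. So for admissible sequences,
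\begin{equation}\label{eq:unique}
\text{if $\alpha r_m=\alpha'r'_m$ for infinitely many $m$, then $\alpha=\alpha'$.}
\end{equation}

\begin{definition}
Let $x_m\colon\Gamma_n\to\mathbb{C}$ with $\sup_m|x_m|_3<\infty$. A \emph{profile} of $(x_m)$ is a weak limit in $\ell_2$, along a subsequence, of $x_mr_m^{-1}$, where $(r_m)$ is admissible. We also count $0$ as a profile.
\end{definition}

\begin{lemma}\label{L:profiles}
Any such sequence has a subsequence whose profiles form a countable compact subset of $\ell_2$, each nonzero profile being a limit along the whole subsequence. One subsequence can be used for countably many sequences. The subsequence and enumerations of the profiles can be taken $\Delta^1_1$ in the data.
\end{lemma}
\begin{proof}
List distinct elements $\gamma_{m,1},\gamma_{m,2},\dots$ covering the support of $x_m$, with $|x_m(\gamma_{m,l})|$ nonincreasing in $l$. These values are $O(l^{-1/2})$, uniformly in $m$. By a diagonal argument, which is arithmetical, pass to a subsequence along which all $x_m(\gamma_{m,l})$ converge. Arrange also that the length and each letter of each $\gamma_{m,l}$, and each product $\gamma_{m,l'}\gamma_{m,l}^{-1}$, either is eventually constant or escapes.

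If $\lim_mx_m(\gamma_{m,l})\neq0$, then $|\gamma_{m,l}|$ is bounded. So eventually $\gamma_{m,l}=\alpha_lr_{m,l}$ with $(r_{m,l})_m$ admissible. For fixed $\alpha$, either $\alpha r_{m,l}$ eventually equals some $\gamma_{m,l'}$, or it eventually differs from each of them, in which case $x_m(\alpha r_{m,l})\to0$. Thus $x_mr_{m,l}^{-1}$ has a weak limit $q_l$.

Let $q$ be a profile given by $(r_m)$, with $q(\alpha)\neq0$. Then $\alpha r_m=\gamma_{m,l}$ for some $l$ and infinitely many $m$, so $q=q_l$ by~\eqref{eq:unique}. If $q_l\neq q_{l'}$ and $F$ is finite, then $Fr_{m,l}$ and $Fr_{m,l'}$ are eventually disjoint, again by~\eqref{eq:unique}. So the squared norms of the distinct profiles are summable, which gives compactness.
\end{proof}

The next theorem is the main step. Its point is that the sets $\CC_\nu$ are defined from the quotients $c$ alone, without knowledge of $y$ or of the $a^m$.

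\begin{theorem}\label{T:tight}
Let $a^m\in\A(y,y_m)$ with $[a^m]\leq K$, and suppose that $a^m_\nu$ is bounded below by $1/K$ whenever $\nu\leq m$. Put $c^m_\nu=(a^\nu_\nu)^{-1}a^m_\nu$ for $\nu\leq m$. Then there are $z\in2^\omega$, an invertible $b\in\A(y,z)$ and a $\Delta^1_1(c)$ sequence of compact sets $\CC_\nu\subseteq\ell_2(\Gamma)$ such that $b_\nu\in a^\nu_\nu\CC_\nu$ for all $\nu$.
\end{theorem}
\begin{proof}
In this proof, definable means $\Delta^1_1(c)$.

\emph{Step 1: profiles.} Apply Lemma~\ref{L:profiles} to all the sequences $(c^m_\nu)_m$ and $(((c^m_\nu)^{-1})^*)_m$, and restrict $m$ to the resulting subsequence. Let $Q_\nu$ be the set of profiles of the first sequence, and $Q'_\nu$ the set of adjoints of profiles of the second. The corresponding sets for $a^m_\nu$ are $a^\nu_\nu Q_\nu$ and $Q'_\nu(a^\nu_\nu)^{-1}$.

As the words $\alpha r_m$ are eventually reduced, a profile $q$ of $(a^m_\nu)_m$ satisfies $|q|_3\leq K$ and $d_t(q)\leq\liminf_md_t(a^m_\nu)$. The lower limit is taken along the whole subsequence, so these profiles, over all $\nu$, form a tame family. By Lemma~\ref{L:inverse} the same holds for the inverses. Multiplying, we see that the definable family
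\[
\mathcal E=\bigcup_\nu Q'_\nu Q_\nu
\]
is $C_K$-tame.

\emph{Step 2: a finite graph.} Fix $\varepsilon>0$, small in terms of $K$. For each $m$, apply Lemma~\ref{L:chains} to the $C_K$-tame family of all $a^m_\nu$ and $(a^m_\nu)^{-1}$ with $\nu\leq m$. We get $L$ and $L$ sequences of edges $\theta=(\theta_m)_m$. Pass to a further subsequence, not necessarily definable, along which
\begin{itemize}
\item $y_m$ converges to some $y_\infty$, and the endpoints of each $\theta_m$ converge;
\item each $\theta_m|n$ is eventually constant or escapes;
\item each equation $\theta_m|n=\theta'_m|n$ eventually holds or eventually fails.
\end{itemize}
Identify two sequences if they eventually agree at every level. Call $\theta$ \emph{stable} if it converges to an edge, with which we identify it, and \emph{escaping} otherwise. These are the edges of a finite graph $G$, whose vertices are $y$, $y_\infty$ and the limits of the endpoints.

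Choose $n_0$ so that distinct vertices and distinct edges of $G$ are separated at level $n_0$, and the escaping edges escape at that level. From now on we consider only stages $n\geq n_0$. We will increase $n_0$ finitely many times.

Let $\Lambda$ be the free product of infinite cyclic groups $\langle u_{\theta,n_0}\rangle$ and groups $\langle s_{\theta,n}\rangle$ of order two, for $\theta$ in $G$ and $n>n_0$. Put $u_{\theta,n+1}=u_{\theta,n}s_{\theta,n+1}$, and define letters, subgroups $\Lambda_n$ and paths between vertices of $G$ as in $\Gamma$. For $r\in\Lambda$, let $r_m\in\Gamma$ be obtained by replacing each $(\theta,n)$ with $\theta_m|n$. For fixed $n$ and large $m$, this embeds $\Lambda_n$ into $\Gamma_n$, and a word is a path exactly when its image is.

A \emph{tail} is an element $r\in\Lambda$ that, in some $\Lambda_n$, is a path of length at most $L$ ending at $y_\infty$, and is empty or begins with a letter of an escaping edge. Let $v(r)$ be its initial vertex. A nontrivial element lies in at most two of the groups, $\Lambda_n$ and $\Lambda_{n+1}$, and its two reduced words then differ by the substitution $u_{\theta,n+1}=u_{\theta,n}s_{\theta,n+1}$. So a tail is a path from $v(r)$ to $y_\infty$ in every $\Lambda_n$ containing it, and each $\Lambda_n$ contains at most $M$ tails, for some $M$.

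Passing to a subsequence once more, we may assume that all the weak limits
\[
q_{r,\nu}=\lim_ma^m_\nu r_m^{-1},\qquad q'_{r,\nu}=\lim_mr_m(a^m_\nu)^{-1}
\]
exist in $\ell_2(\Gamma)$. They vanish unless $r\in\Lambda_n$. Indeed, suppose that $\alpha r_m\in\Gamma_n$ for infinitely many $m$, so that $\alpha\in\Gamma_{\geq n_0}$. This group is the free product of the factors $\langle u_{t'}\mid t'\supseteq t\rangle$, $t\in\T_{n_0}$, and $\Gamma_n$ is the free product of its intersections with them. For large $m$ the syllables of $r_m$ are syllables of $\alpha r_m$, and so lie in $\Gamma_n$. Collapsing the tree above $\theta_m|n_0$ onto the branch $\theta_m$ shows that the syllables of $r$ lie in $\Lambda_n$.

For $r\in\Lambda_n$ the limits are profiles as in Step 1. They are supported on $\Pi_n(y,v(r))$ and $\Pi_n(v(r),y)$ respectively. For every tail,
\begin{equation}\label{eq:link}
\norm{q_{r,\nu}-q_{r,\nu+1}}+\norm{q'_{r,\nu}-q'_{r,\nu+1}}\leq C_K/n.
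\end{equation}

We now fix $\nu$ and drop it from the notation. Let $F\subseteq\Gamma_n$ be a finite set containing all words of length at most $L$ in the letters of the stable edges. For large $m$, the sets $Fr_m$ are disjoint, and they cover all elements of $\Pi_n(y,y_m)$ of length at most $L$ with indices on the edges $\theta_m$. The part of $a^m$ outside these sets has $|\cdot|_2$-norm at most $\varepsilon$. Let $m\to\infty$, then let $F$ increase, and argue likewise for the inverse. By~\eqref{eq:RD} we get $\sum_r(\norm{q_r}^2+\norm{q'_r}^2)\leq C_K$ and
\[
\limsup_m\Bigl\|a^m-\sum_rq_rr_m\Bigr\|\leq C\varepsilon,\qquad\limsup_m\Bigl\|(a^m)^{-1}-\sum_rr_m^{-1}q'_r\Bigr\|\leq C\varepsilon.
\]
Multiply these in both orders. Since $r_mr_m'^{-1}$ escapes for $r\neq r'$, taking a weak limit in one of the products gives
\begin{equation}\label{eq:products}
\limsup_m\Bigl\|\sum_{r',r}r_m'^{-1}q'_{r'}q_rr_m-1\Bigr\|\leq C_K\varepsilon,\qquad\Bigl\|\sum_rq_rq'_r-1\Bigr\|\leq C_K\varepsilon.
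\end{equation}

\emph{Step 3: a definable component.} Let $\eta=\varepsilon/M^3$, and apply Lemma~\ref{L:chains} to $\mathcal E$ with accuracy $\eta/C$. The resulting set $J$ is definable. The edges meeting $J$ in an infinite set form a finite set $\Theta$, which covers all but finitely many elements of $J$. Each of them is definable, being determined by $J$ and a finite initial segment. Add these edges to $G$ as stable edges, keeping the same tails, and increase $n_0$. Then at each time,
\[
\norm{q'_{r'}q_r-e_{r'r}}\leq\eta
\]
for a finite linear combination $e_{r'r}$ of paths from $v(r')$ to $v(r)$ that use only edges of $\Theta$. Partition the vertices of $G$ into the components determined by $\Theta$. Then $e_{r'r}=0$ if $v(r')$ and $v(r)$ lie in different components.

For a union $D$ of components, let $f_D=\sum_{v(r)\in D}q_rq'_r$. Then $\norm{f_D}\leq C_K$, and $\norm{f_D-f_D^2}\leq C_K\varepsilon$ by~\eqref{eq:products}. By~\eqref{eq:link}, $\norm{f_{D,\nu}-f_{D,\nu+1}}\to0$.

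Let $\nu$ be the last time of a large stage $n$. The restriction of $f_{D,\nu+1}$ to $\Gamma_n$ is close to $f_{D,\nu}$, and it lies in the reduced $C^*$-algebra of the free group $\Gamma_n\cap\Gamma_{n+1}$. By the theorem of Pimsner and Voiculescu~\cite{PV}, the only idempotents of this algebra are $0$ and $1$. As $\varepsilon$ is small, holomorphic functional calculus shows that $f_{D,\nu}$ is within $1/4$ of some $\chi(D)\in\{0,1\}$.

If $\norm f\leq1/2$, then $\norm f\leq2\norm{f-f^2}$, and likewise for $1-f$. So $f_D$ stays within $1/4$ of $\chi(D)$ at all later times. The function $\chi$ is additive, and it is $1$ on the set of all vertices by~\eqref{eq:products}. Hence $\chi(D)=1$ for a single component $D$, which we now fix.

For $v(r)\notin D$ we have $\norm{q_r}\leq2\norm{f_Dq_r}\leq C_KM\eta$, and similarly $\norm{q'_r}\leq C_KM\eta$. An embedding of groups preserves convolution norms. So the first inequality of~\eqref{eq:products} gives, in the group algebra of $\Lambda_n$,
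\begin{equation}\label{eq:abstract}
\Bigl\|\sum_{v(r'),v(r)\in D}r'^{-1}e_{r'r}r-1\Bigr\|\leq C_K\varepsilon.
\end{equation}

\emph{Step 4: replacing the other edges.} Let $\rho$ fix the vertices of $D$ and send all other vertices of $G$ to one vertex of $D$. Let $\rho$ fix the edges of $\Theta$ that lie in $D$. To every other edge of $G$, say from $v$ to $v'$, assign an edge of $\T$ from $\rho(v)$ to $\rho(v')$, computed from a walk along $\Theta$. Choose these new edges distinct from each other and from those of $\Theta$. After increasing $n_0$, we obtain an embedding $\rho\colon\Lambda\to\Gamma$ that preserves letters and paths.

Put $z=\rho(y_\infty)$ and
\[
b_\nu=\sum_{v(r)\in D}q_{r,\nu}\,\rho(r),\qquad b'_\nu=\sum_{v(r)\in D}\rho(r)^{-1}q'_{r,\nu}.
\]
Since $\rho$ fixes each $e_{r'r}$ in~\eqref{eq:abstract}, we have $\norm{b'_\nu b_\nu-1}\leq C_K\varepsilon\leq1/2$. So the $b_\nu$ are uniformly bounded below.

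Let $b_\nu=0$, for the moment, at the stages before $n_0$. We check that $b\in\A(y,z)$. The supports are correct, $|b_\nu|_3$ is bounded, and~\eqref{eq:link} bounds $n\norm{b_\nu-b_{\nu+1}}$. If $t$ lies on no stable edge and no new edge, then $o_t(b_\nu)\leq M\liminf_mo_t(a^m_\nu)$. An antichain contains only boundedly many other $t$. So $[b]<\infty$, and $y\mathrel{E}z$ by Lemma~\ref{L:reduction}.

At each of the finitely many times before stage $n_0$, both $\Pi_n(y,y_\nu)$ and $\Pi_n(y,z)$ are therefore nonempty. Choose $\gamma_\nu\in\Pi_n(y_\nu,z)$, redefine $b_\nu=a^\nu_\nu\gamma_\nu$, and put $\CC_\nu=\{\gamma_\nu\}$. Now $b$ is invertible by Lemma~\ref{L:inverse}.

If $D$ contains an edge of $\Theta$, then all edges in the range of $\rho$ are definable. Otherwise they have the form $(z,z,w)$ with $w$ computable, which leaves only $2^n$ possibilities for each restriction to level $n$. In both cases there is a definable sequence of finite sets $F'_n\subseteq\Gamma_n$ containing $\rho(r)$ for every tail $r\in\Lambda_n$. For $n\geq n_0$, let $\CC_\nu$ be the set of sums of $M$ elements of $Q_\nu F'_n$.
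\end{proof}

\section{Modules}\label{S:modules}

\begin{definition}
A \emph{module} is a Banach space with a sequence $(\pi_k)$ of bounded operators on it. A \emph{homomorphism} is a bounded operator that intertwines the two sequences.
\end{definition}

\begin{lemma}\label{L:module}
There are a space $W$ and module structures $W^y=(W,(\pi^y_k))$, $y\in2^\omega$, such that the following hold.
\begin{enumerate}
\item $W$ embeds into $\LL$, has a finite-dimensional decomposition, and has $U$ as a direct summand.
\item Each $\pi^y_k$ depends on only finitely many digits of $y$.
\item The homomorphisms $W^z\to W^y$ correspond to the pairs $(\lambda,a)\in\R\times\A(y,z)$. The correspondence respects composition, and the operator norm is uniformly equivalent to $|\lambda|+[a]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each time $\nu$, let $\HH_\nu$ be a copy of complex $\ell_2(\Gamma)$, with unit vector $\delta_\nu$ at the identity. Let $\HH'_\nu$ be the space of functions on $\Gamma_n$ with the norm $|\cdot|_3$. Let $\HH$ be the Hilbert sum of all these spaces, viewed as a real space. Consider the following operators on $\HH$:
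\begin{itemize}
\item multiplication by $\sqrt{-1}$, and the projections onto the summands;
\item the right translations on each $\HH_\nu$, and the inclusions $\HH'_\nu\to\HH_\nu$;
\item for $\beta\in2^n$, the coordinate projection of $\HH_\nu$ onto $\Pi_n(y,\beta)$.
\end{itemize}
An operator $A$ intertwines the list for $z$ with the list for $y$ exactly when it acts on $\HH_\nu$ and $\HH'_\nu$ as left convolution by a function $a_\nu=A\delta_\nu$ supported on $\Pi_n(y,z)$. By~\eqref{eq:RD}, its norm is equivalent to $\sup|a_\nu|_3$.

Let $\mathcal S$ be the countable collection of the following finite families of operators on $\HH$. For each $\nu$, take the family whose only member is $n$ times the identity map $\HH_\nu\to\HH_{\nu+1}$. For each finite antichain and each assignment of a time $\nu_t$ to its elements $t$, take the family of the projections $V_{n,t}$ acting on $\HH_{\nu_t}$, where $n$ is the stage of $\nu_t$. Put
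\[
W=U\oplus\HH\oplus\Bigl(\sum_{S\in\mathcal S}\ell_p(S;\HH)\oplus\ell_{3/2}(S;\HH)\Bigr)_{\ell_p}.
\]
For $V\in S\in\mathcal S$, let $f_{S,V}$ and $h_{S,V}$ be the corresponding coordinates in $\ell_p(S;\HH)$ and $\ell_{3/2}(S;\HH)$, viewed as maps $W\to\HH\subseteq W$. The operators of $W^y$ are the projections onto $U$ and $\HH$, a countable dense set of the rank one operators on $U$, the operators listed above, and all maps $f_{S,V}$ and $h_{S,V}+Vf_{S,V}$.

A homomorphism is a scalar $\lambda$ on $U$ and an operator $A$ as above on $\HH$. On the coordinates $(f,h)$ indexed by $(S,V)$, it must act by
\[
(f,h)\mapsto(Af,\ Ah+[A,V]f).
\]
Conversely, these formulas define a homomorphism whenever they are bounded. The diagonal operator $([A,V])_{V\in S}$ from $\ell_p(S;\HH)$ to $\ell_{3/2}(S;\HH)$ has norm $(\sum_V\norm{[A,V]}^\kappa)^{1/\kappa}$. This proves (iii). Items (i) and (ii) are clear, as $\ell_{3/2}(\HH)$ embeds into $L_{3/2}$.
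\end{proof}

\begin{theorem}\label{T:module}
If a $\Delta^1_1(x)$ module $W'$ is isomorphic to some $W^y$, then there are $z$ and a module isomorphism $W^z\to W'$, both $\Delta^1_1(x)$.
\end{theorem}
\begin{proof}
Fix a module isomorphism $\iota\colon W'\to W^y$. We claim that for some integer $K$ and every time $m$, there is a $\Delta^1_1(x)$ pair $(y_m,A_m)$, where $A_m\colon W^{y_m}\to W'$ is a homomorphism of norm at most $K$ that is bounded below by $1/K$ on $\HH_\nu$ for all $\nu\leq m$.

Let $n$ be the stage of $m$. Choose an eventually zero $y_m$ with $y_m|n+1=y|n+1$. Let $\phi$ be the scalar sequence that equals $1$ up to the end of stage $n$, decreases linearly to $0$ during stage $n+1$, and then stays $0$. Then $\phi\in\A(y,y_m)$, and $\iota^{-1}\circ(0,\phi)$ has norm at most some $K$ independent of $m$.

The homomorphisms $W^{y_m}\to W'$ of norm at most $K$ form a compact convex $\Delta^1_1(x)$ set. Its $\Delta^1_1(x)$ elements are weakly dense, and hence strongly dense by convexity. So we can choose such an element $A_m$, with $\iota A_m=(\lambda_m,a^m)$, for which $|a^m_\nu-1|_0$ is as small as we like for $\nu\leq m$. By~\eqref{eq:RD} we can thus arrange $\norm{a^m_\nu-1}\leq1/2$. This proves the claim, provided $K\geq2\norm\iota$.

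By~\ref{E2} there is a $\Delta^1_1(x)$ sequence of pairs as in the claim. The associated $a^m$ satisfy the hypotheses of Theorem~\ref{T:tight}, with another constant. Moreover $c$ is $\Delta^1_1(x)$, because $c^m_\nu$ is the unique vector of $\HH_\nu$ that $A_\nu$ maps to $A_m\delta_\nu$. Let $b$ and $\CC_\nu$ be given by that theorem.

Consider the pairs $(z,A)$ in which $A\colon W^z\to W'$ is a homomorphism of norm at most $K'$, bounded below by $1/K'$ on $U$ and on each $\HH_\nu$, and $A\delta_\nu\in A_\nu\CC_\nu$ for all $\nu$. They form a $\Delta^1_1(x)$ set. For a large integer $K'$ it is nonempty, as $\iota^{-1}\circ(1,b)$ shows. It is also compact. Indeed, along a weakly convergent sequence of its members, each term $a_\nu$ of $\iota A$ converges in $\ell_2$, hence in operator norm by~\eqref{eq:RD}, and so the lower bounds persist. By~\ref{E1} the set has a $\Delta^1_1(x)$ member, which is an isomorphism by Lemma~\ref{L:inverse}.
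\end{proof}

\section{Banach Spaces}\label{S:spaces}

We now construct spaces $X^y$ whose operators, modulo the weakly approximable ones, are exactly the homomorphisms between the modules $W^y$.

\subsection{Random vectors}

Let $N_n=2^{10^n}$ and $M_n=2^{n^2}$. All estimates in this section are for large $n$. Quantities $2^{O(n)}$ are negligible compared with any positive power of $M_n$, and quantities $2^{O(n^2)}$ compared with any positive power of $N_n$.

Let $H_n$ be a Euclidean space of dimension $N_n$, let $H$ be the Hilbert sum of these spaces, and let $H_{\leq n}=H_0\oplus\dots\oplus H_n$. For $n\geq1$, take disjoint index sets $I_n=I^0_n\cup I^1_n$ with $|I^0_n|=|I^1_n|=N_{n+3}$. For $i\in I_n$ we choose unit vectors $g_i\in H_n$ and $g'_i\in H_{n-1}$. Let $\D_n$ be the family of the chosen vectors that lie in $H_n$, so that $|\D_n|\leq4N_n^{10^4}$.

\begin{lemma}\label{L:random}
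The vectors can be chosen so that the following hold for all large $n$.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $|\ip e{e'}|\leq N_n^{-0.45}$ for distinct $e,e'\in\D_n$.
\item\label{R2} The averages of $g_i\otimes g_i$, $g'_i\otimes g'_i$ and $g_i\otimes g'_i$ over $I^0_n$, and over $I^1_n$, are within $1/N_n$ in trace norm of $N_n^{-1}1_{H_n}$, $N_{n-1}^{-1}1_{H_{n-1}}$ and $0$ respectively.
\item\label{R3} Any $N_n$ members $e$ of $\D_n$ satisfy $\sum_e\ip xe^2\leq16^n|x|^2$ for all $x$.
\item\label{R4} Let $B\colon H_n\to H_{\leq n+2}$ be an operator whose compression to $H_n$ has trace $0$. Then all but $N_{n+2}^3$ indices $i\in I_n$ satisfy $|\ip{Bg_i}e|\leq N_n^{-0.2}\norm B$ for every $e\in\D_0\cup\dots\cup\D_{n+2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the vectors independently and uniformly on the spheres. We show that the probabilities of failure are summable. For~\ref{R1} this follows from concentration on the sphere. In~\ref{R2}, each difference has expected squared Hilbert--Schmidt norm at most $1/N_{n+3}$, and Markov's inequality suffices. For~\ref{R3}, fix unit vectors $x$ and $(\lambda_e)$. Then $\sum\lambda_e\ip xe>4^n/2$ has probability at most $\exp(-16^nN_n/8)$. Take a union bound over two $1/4$-nets of size $9^{N_n}$ and the at most $|\D_n|^{N_n}$ choices of members.

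By~\ref{R1}, the Gram matrix of at most $N_n^{0.45}$ members of $\D_n$ has norm at most $2$. Hence
\begin{equation}\label{eq:few}
\text{if $|x|\leq1$, then at most $2N_n^{0.4}$ members $e\in\D_n$ have $|\ip xe|>N_n^{-0.2}$.}
\end{equation}

Suppose that~\ref{R1} holds and~\ref{R4} fails for some $B$ of norm one. Pair each exceptional $g_i$ with a vector $e$ witnessing the failure. By~\eqref{eq:few} applied to $B^*e$, each vector occurs in at most $1+2N_n^{0.4}$ pairs. So there are $s=N_{n+2}^2$ pairs involving disjoint sets of vectors.

Replace $B$ by a nearby element of a fixed $N_n^{-0.2}/2$-net of such operators, of size at most $e^s$. For a fixed element of the net and fixed disjoint pairs, the events $|\ip{Bg_i}e|>N_n^{-0.2}/2$ are independent. By concentration, each has probability at most $2\exp(-N_n^{0.6}/C)$. When $e=g_i$, this uses that the trace is $0$. There are at most $N_{n+7}^{2s}$ choices of pairs, so the total probability is summable.
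\end{proof}

By the Gram bound and~\eqref{eq:few}, the $\ell_{p/2}$-norm of $(\ip xe)_{e\in\D_n}$ is at most $C|x|$.

\subsection{The spaces}

Replace the sequence $(\pi^y_k)$ by a list of all integer multiples of its members, with long blocks of zeros inserted, in the same way for all $y$. This does not change the homomorphisms. We can arrange that $\norm{\pi^y_n}\leq2^n$ for all $n\geq1$. We can also arrange that there are infinitely many \emph{cutting levels} $n$, each with an operator $P_n$ on $W$ of rank at most $n$, such that $P_n\to1$ strongly along these levels and, for all $y$,
\begin{equation}\label{eq:cutting}
\pi^y_{n+1}=\pi^y_{n+2}=0,\qquad\sum_{l\leq n}|I_l|\,\norm{[P_n,\pi^y_l]}\leq1.
\end{equation}
Indeed, the finitely many members already placed take finitely many values as $y$ varies. By Lemma~\ref{L:convex}, some convex combination of late partial sum projections of $W$ almost commutes with all of them. We then insert enough zeros before placing the next member.

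View $\xi\in H_{\leq n}\otimes W$ as an operator $H\to W$. Let $\norm\xi_\gamma$ be the norm of $\sum_k\gamma_k\xi(e_k)$ in $L_2(W)$, where $(e_k)$ is an orthonormal basis and the $\gamma_k$ are independent standard Gaussians. For $i\in I_n$ put
\[
v_i(\xi)=M_n\xi(g_i)+\rho_i\xi(g'_i),\qquad\rho_i=\begin{cases}2^n&\text{if }i\in I^0_n,\\ \pi^y_n&\text{if }i\in I^1_n.\end{cases}
\]

\begin{definition}
The space $X^y$ is the completion of $\bigcup_nH_{\leq n}\otimes W$ under the norm
\[
\norm\xi=\norm\xi_\gamma+\Bigl(\sum_i\norm{v_i(\xi)}^p\Bigr)^{1/p}.
\]
\end{definition}

By Kahane's inequality, $X^y$ embeds into $\LL$. Its elements are compact operators $H\to W$. The functionals $\xi\mapsto w^*(\xi(h))$ separate points, so by reflexivity they span a dense subspace of the dual. The norm of a fixed $\xi\in H_{\leq n}\otimes W$ is a locally constant function of $y$, so the code of $X^y$ depends continuously on $y$. A homomorphism $A\colon W^z\to W^y$ induces a bounded operator $1\otimes A\colon X^z\to X^y$.

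We record two estimates. Interpolation between $\ell_{p/2}$ and $\ell_\infty$ gives, for $h\in H_{\leq n+2}$ and $\norm w\leq1$,
\begin{equation}\label{eq:tensor}
\Bigl(\sum_i\norm{v_i(h\otimes w)}^p\Bigr)^{1/p}\leq2^{O(n^2)}|h|^{1/2}\max_e|\ip he|^{1/2},
\end{equation}
where $e$ ranges over all the chosen vectors. In particular $\norm{h\otimes w}\leq2^{O(n^2)}|h|$. Next, embed $W$ into the $p$-concave lattice $\LL$ and apply the scalar estimate pointwise. The resulting square function has norm at most $C\norm\xi_\gamma$, so
\begin{equation}\label{eq:vector}
\Bigl(\sum_{e\in\D_n}\norm{\xi(e)}^p\Bigr)^{1/p}\leq C\norm\xi_\gamma.
\end{equation}

\subsection{The symbol of an operator}

For $T\colon X^z\to X^y$, define an operator $\tau_n(T)$ on $W$ by
\[
\tau_n(T)w=\frac1{N_n}\sum_kT(e_k\otimes w)(e_k),
\]
where $(e_k)$ is an orthonormal basis of $H_n$.

\begin{lemma}\label{L:symbol}
The limit $\sigma(T)=\lim_n\tau_n(T)$ exists and is a homomorphism $W^z\to W^y$, and $\norm{\sigma(T)-\tau_n(T)}\leq3\cdot2^{-n}\norm T$ for large $n$. The map $\sigma$ is weak operator continuous on bounded sets and vanishes on weakly approximable operators. Moreover $\sigma(1\otimes A)=A$.
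\end{lemma}
\begin{proof}
Let $\norm T,\norm w\leq1$, and let $I$ be $I^0_n$ or $I^1_n$. Let $\rho$ and $\rho'$ be the common values of $\rho_i$, $i\in I$, for $X^z$ and $X^y$. For $i\in I$ put
\[
\xi_i=g'_i\otimes w-M_n^{-1}g_i\otimes\rho w\in X^z.
\]
Then $v_i(\xi_i)=0$. By~\ref{R1}, every other $v_j(\xi_i)$ has norm at most $2^{O(n^2)}N_{n-1}^{-0.45}$, and at most $6N_{n-1}^{p/10}$ of them are nonzero. So $\norm{\xi_i}\leq2$, and $\norm{v_i(T\xi_i)}\leq2$.

Expand $v_i(T\xi_i)$ into four terms and average over $I$. The bilinear maps $(h,x)\mapsto T(h\otimes w)(x)$ on $H_{\leq n}$ have norm $2^{O(n^2)}$. So by~\ref{R2}, the average is $\rho'\tau_{n-1}(T)w-\tau_n(T)\rho w+o(1)$. Therefore
\[
\norm{\rho'\tau_{n-1}(T)-\tau_n(T)\rho}\leq3.
\]
With $I=I^0_n$ this gives the convergence and its rate. With $I=I^1_n$ it then gives $\norm{\pi^y_n\sigma(T)-\sigma(T)\pi^z_n}\leq12$ for large $n$. Since all integer multiples occur in the sequence, $\sigma(T)$ is a homomorphism.

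Continuity follows from the uniform rate of convergence. If $T$ has rank one, then $\norm{\tau_n(T)}\leq2^{O(n^2)}/N_n$, so $\sigma(T)=0$. The remaining claims follow at once.
\end{proof}

\begin{lemma}\label{L:thin}
Let $T\colon X^z\to X^y$, $w\in W$ and $w^*\in W^*$ have norm at most $1$. Define $B\colon H_n\to H_{\leq n+2}$ by
\[
\ip h{Bx}=w^*\bigl(T(h\otimes w)(x)-\ip hx\,\tau_n(T)w\bigr).
\]
Then $\norm B_{\mathrm{HS}}^2\leq2^nN_n/M_n$ for large $n$, uniformly in $T$, $w$ and $w^*$.
\end{lemma}
\begin{proof}
We have $\norm B\leq2^{O(n^2)}$, and the compression of $B$ to $H_n$ has trace $0$. So
\[
\mu:=\frac{\norm B_{\mathrm{HS}}^2}{N_n}=\frac1{N_n}\sum_kw^*\bigl(T(Be_k\otimes w)(e_k)\bigr).
\]
By~\ref{R2}, this differs by at most $2^{O(n^2)}/N_n$ from the average of $w^*(T(Bg_i\otimes w)(g_i))$ over $i\in I_n$. The definition of $v_i$ gives $\norm{\xi(g_i)}\leq2^nM_n^{-1}\norm\xi$ for all $\xi$. By~\ref{R4} and~\eqref{eq:tensor}, the average of $\norm{Bg_i\otimes w}$ exceeds that of $|Bg_i|$ by at most $o(1)$. By~\ref{R2}, the latter is at most $\sqrt\mu+o(1)$. Hence $\mu\leq2^nM_n^{-1}(\sqrt\mu+o(1))$, and the claim follows.
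\end{proof}

Fix a cutting level $n$. Using an Auerbach basis of the range, write $P=P_n=\sum_lw^*_l\otimes w_l$ with at most $n$ terms, $\norm{w_l}=1$ and $\norm{w^*_l}\leq C$. For $k\in\{n,n+1\}$ and $J\subseteq I_{k+1}$, define a finite rank operator on $X^y$ by
\[
\Phi_{k,J}\xi=P\xi_{\leq k}-M_{k+1}^{-1}\sum_{j\in J}g_j\otimes\rho_jP\xi(g'_j),
\]
where $\xi_{\leq k}$ is the restriction of $\xi$ to $H_{\leq k}$. By~\eqref{eq:cutting}, the $\rho_j$ here are scalars.

\begin{lemma}\label{L:cut}
If $|J|\leq n^2N_k$, then
\[
\norm{\Phi_{k,J}\xi}\leq C\norm\xi+2^{k+1}\Bigl(\sum_{i\in I_{k+1}\setminus J}\norm{P\xi(g'_i)}^p\Bigr)^{1/p}.
\]
\end{lemma}
\begin{proof}
Let $\norm\xi\leq1$, and write $\Phi_{k,J}\xi=P\xi_{\leq k}-\zeta$. By~\ref{R3}, each sequence $(w^*_l\xi(g'_j))_{j\in J}$ has $\ell_2$-norm $2^{O(n)}$. The vectors $g_j$, $j\in J$, have Gram matrix of norm at most $2$. So $\norm\zeta_\gamma\leq2^{O(n)}/M_{k+1}$. This bounds the Gaussian norm of $\Phi_{k,J}\xi$. By~\eqref{eq:vector} it also bounds the contribution of $I_{k+2}$, and higher levels contribute nothing.

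At levels up to $k$ we have $v_i(\Phi_{k,J}\xi)=Pv_i(\xi)+[\rho_i,P]\xi(g'_i)$, which is controlled by~\eqref{eq:cutting}. Finally, for $i\in I_{k+1}$,
\[
v_i(\Phi_{k,J}\xi)=\rho_iP\xi(g'_i)-\sum_{j\in J}\ip{g_j}{g_i}\rho_jP\xi(g'_j).
\]
If $i\in J$, the term $j=i$ cancels the first term. By~\ref{R1}, the terms with $j\neq i$ contribute at most $2^{O(n)}|J|N_{k+1}^{-0.45}|I_{k+1}|^{1/p}=o(1)$ to the norm.
\end{proof}

\begin{theorem}\label{T:kernel}
An operator $T\colon X^z\to X^y$ is weakly approximable if and only if $\sigma(T)=0$. Consequently $\sigma(TS)=\sigma(T)\sigma(S)$ for all composable $S$ and $T$.
\end{theorem}
\begin{proof}
Let $\norm T\leq1$ and $\sigma(T)=0$, and fix a large cutting level $n$. Suppose that $\norm\xi_\gamma\leq C$ and $k\in\{n,n+1\}$. Then $(\norm{P\xi(e)})_{e\in\D_k}$ has $\ell_{p/2}$-norm at most $Cn$. By interpolation and the Gram bound:
\begin{itemize}
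\item[$(*)$] the terms of this sequence not exceeding $M_n^{-1/5}$ have $\ell_p$-norm $o(2^{-n})$, and there are at most $M_n^{1/2}$ other terms.
\end{itemize}

We first cut the target. Let $B_{ll'}$ be the operator of Lemma~\ref{L:thin} for $w_l$ and $w^*_{l'}$. Let $J$ be the set of $i\in I_{n+1}$ with $|B_{ll'}g'_i|>M_n^{-1/4}$ for some $l,l'$. If $N_n$ indices qualified for the same pair, then~\ref{R3} would give
\[
N_nM_n^{-1/2}\leq16^n\norm{B_{ll'}}_{\mathrm{HS}}^2\leq2^{O(n)}N_n/M_n,
\]
which is false. So $|J|\leq n^2N_n$. The operator $R=\Phi_{n,J}T$ has rank at most $2nN_n$, and it has norm $2^{O(n)}$ by Lemma~\ref{L:cut} and~\eqref{eq:vector}.

We next cut the domain. Let $J'$ be the set of $i\in I_{n+2}$ with $\norm{R(g_i\otimes w_l)}>1$ for some $l$. For $h\in H_{n+2}$ we have $\norm{R(h\otimes w_l)}\leq2^{O(n^2)}|Q_lh|$, where $Q_l$ is an orthogonal projection of rank at most $2nN_n$. By the Gram bound, the sum of $|Q_lg_i|^2$ over any $N_{n+1}$ indices is at most $4nN_n$. So $|J'|\leq N_{n+1}$. Put $T_n=R\Phi_{n+1,J'}$.

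We show that $\norm{T_n}\leq C$. Let $\norm\xi\leq1$. Let $J''$ consist of $J'$ and all $i\in I_{n+2}$ with $\norm{P\xi(g'_i)}>M_n^{-1/5}$, and put $\eta=\Phi_{n+1,J''}\xi$. By $(*)$ and Lemma~\ref{L:cut}, $\norm\eta\leq C$. By the definition of $J'$,
\[
\norm{T_n\xi-R\eta}\leq2^{O(n)}M_n^{1/2}/M_{n+2}=o(1).
\]
Write $\eta=\sum_lh_l\otimes w_l$, where $h_l\in H_{\leq n+2}$ and $|h_l|\leq C$. Put $\eta'=T\eta-\tau_n(T)\circ\eta$. Then $\norm{\eta'}_\gamma\leq C$, and for $i\in I_{n+1}\setminus J$,
\[
\norm{P\eta'(g'_i)}\leq\sum_{l,l'}|\ip{h_l}{B_{ll'}g'_i}|\leq M_n^{-1/5}.
\]
Lemma~\ref{L:cut}, $(*)$ and~\eqref{eq:vector} now give
\[
\norm{R\eta}\leq C+2^{n+1}\bigl(o(2^{-n})+C\norm{\tau_n(T)}\bigr).
\]
This is bounded, because $\norm{\tau_n(T)}\leq3\cdot2^{-n}$.

For $\xi\in H_{\leq k}\otimes W$, $h\in H_{\leq k}$ and $n>k$, we have $(T_n\xi)(h)=P_n\bigl(T(P_n\xi)(h)\bigr)$, which tends to $(T\xi)(h)$. So $T_n\to T$ in the weak operator topology. The converse is part of Lemma~\ref{L:symbol}. For the last claim, $T-1\otimes\sigma(T)$ and $S-1\otimes\sigma(S)$ are weakly approximable, and hence so is $TS-1\otimes\sigma(T)\sigma(S)$.
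\end{proof}

\begin{theorem}\label{T:rigid}
Let $Y$ embed into $\LL$, and let $S\colon X^y\to Y$ and $T\colon Y\to X^y$ be such that $1-TS$ and $1-ST$ are weakly approximable. Then $Y\cong X^y$.
\end{theorem}
\begin{proof}
It suffices to factor the identity of $U$ through $R=TS$. Then $U$ is complemented in both spaces, and Lemma~\ref{L:stable} gives $X^y\cong X^y\oplus U\cong Y\oplus U\cong Y$.

Let $(U_k)$ be the unconditional decomposition of $U$, with projections $Q_k\colon W\to U_k$. We choose unit vectors $x_k\in H_{n_k}$, with $n_1<n_2<\dots$, and define $A\colon U\to X^y$ and $A'\colon X^y\to U$ by
\[
Au=\sum_kx_k\otimes Q_ku,\qquad A'\xi=\sum_kQ_k\xi(x_k).
\]
By unconditionality and finite cotype, $\norm{Au}_\gamma\leq C\norm u$. Also $A'\xi$ is the average over signs of $(\sum_k\epsilon_kQ_k)(\sum_l\epsilon_l\xi(x_l))$, so $\norm{A'\xi}\leq C\norm\xi_\gamma$.

Suppose that $x_1,\dots,x_{k-1}$ are chosen, and let $x$ be uniform on the sphere of $H_n$. As $n\to\infty$, the following hold in probability, uniformly for $u$ in the unit ball of $U_1\oplus\dots\oplus U_k$.
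\begin{itemize}
\item $\sum_i\norm{v_i(x\otimes u)}^p\to0$, by concentration and~\eqref{eq:tensor}.
\item $Q_kR(x\otimes u)(x)\to Q_ku$, by Lemma~\ref{L:thin} and $\sigma(R)=1$.
\item $R(x_l\otimes u)(x)\to0$ for $l<k$, as the elements of $X^y$ are compact operators.
\item $Q_lR(x\otimes u)(x_l)\to0$ for $l<k$, as $x\otimes u$ is bounded, by the first item, and tends weakly to $0$.
\end{itemize}
So we can choose the $x_k$ so that $A$ is bounded and the norms of the matrix blocks of $A'RA-1$ sum to less than $1$. Then $A'RA$ is invertible.
\end{proof}

\section{Borel Classes}\label{S:borel}

\begin{proof}[Proof of the Main Theorem]
If $y\mathrel{E}z$, then Lemmata~\ref{L:reduction} and~\ref{L:module} give a module isomorphism $A$, and $1\otimes A$ is an isomorphism $X^z\to X^y$. Conversely, the symbol of an isomorphism $X^z\to X^y$ is a module isomorphism by Theorem~\ref{T:kernel}, and the same lemmata give $y\mathrel{E}z$. This proves (i).

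Call $(z,S,T)$ a \emph{certificate} for $Y$ if $Y$ embeds into $\LL$, and $S\colon X^z\to Y$ and $T\colon Y\to X^z$ are inverse to each other modulo weakly approximable operators. This is a Borel condition. Indeed, on a reflexive space weak approximability can be tested with a Borel sequence that is norm dense in the finite rank operators. By Theorem~\ref{T:rigid}, a certificate implies $Y\cong X^z$.

We show that every $Y\in\B$ has a $\Delta^1_1(Y)$ certificate. By~\ref{E2}, $\B$ is then coanalytic. It is clearly analytic, so it is Borel, and~\ref{E2} also provides $\psi$.

Fix $Y\in\B$. A \emph{witness} is a pair $(y,\varphi)$ where $\varphi\colon Y\to X^y$ is an isomorphism. Suppose that a set is defined from a witness by a $\Delta^1_1$ condition, and does not depend on the witness. Then it can be defined by quantifying over witnesses either existentially or universally, so it is $\Delta^1_1(Y)$.

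The pairs $(z,S)$ with $S\colon X^z\to Y$ and $\norm S\leq1$ form a compact $\Delta^1_1(Y)$ set. Let $(z_k,S_k)$ be a dense $\Delta^1_1(Y)$ sequence in it. Given a witness, define a map on finitely supported sequences in $W$ by
\[
\iota_\varphi((w_k)_k)=\sum_k\sigma(\varphi S_k)w_k.
\]
It intertwines the operators $(w_k)\mapsto(\pi_n^{z_k}w_k)$ with $\pi^y_n$. For small $\lambda>0$, the pair $(y,\lambda\varphi^{-1})$ is a limit of pairs $(z_k,S_k)$. By the uniform rate in Lemma~\ref{L:symbol}, $\sigma(\varphi S_k)w\to\lambda w$ weakly along these pairs. So $\iota_\varphi$ has dense range.

For another witness we have $\iota_{\varphi'}=\sigma(\varphi'\varphi^{-1})\iota_\varphi$. So the set of seminorms equivalent to $\norm{\iota_\varphi(\cdot)}$ does not depend on the witness. If we code seminorms by their values on a countable dense set, it is $\sigma$-compact. By~\ref{E1} it has a $\Delta^1_1(Y)$ element. The completion under this seminorm is a $\Delta^1_1(Y)$ module $W'$, and every $\iota_\varphi$ extends to a module isomorphism $W'\to W^y$.

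By Theorem~\ref{T:module}, there are $z$ and a module isomorphism $A\colon W^z\to W'$, both $\Delta^1_1(Y)$. Consider the pairs $S\colon X^z\to Y$ and $T\colon Y\to X^z$ with
\[
\sigma(\varphi S)=\iota_\varphi A,\qquad\sigma(T\varphi^{-1})=(\iota_\varphi A)^{-1}.
\]
They form a $\sigma$-compact set that does not depend on the witness. It is nonempty, as $S=\varphi^{-1}(1\otimes\iota_\varphi A)$ and $T=S^{-1}$ show. By~\ref{E1} it has a $\Delta^1_1(Y)$ element $(S,T)$. Both $TS$ and $\varphi ST\varphi^{-1}$ have symbol $1$. So $(z,S,T)$ is a certificate by Theorem~\ref{T:kernel}.
\end{proof}

\section{Scott Rank and Scott Sentences}\label{S:scott}

\subsection{The complexity of a single class}

All the spaces constructed embed into $\LL$, so after renorming they are uniformly convex.

\begin{theorem}\label{T:class}
There is $\xi<\omega_1$ such that for every analytic set $A$ with $\emptyset\neq A\subsetneq2^\omega$, there is a uniformly convex space $X_A$ with the following properties.
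\begin{enumerate}
\item $A$ is the preimage of $[X_A]$ under a continuous map.
\item $[X_A]$ is the preimage of $A$ under a $\boldsymbol\Sigma^0_\xi$-measurable map.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\mathbf A\subseteq2^\omega\times2^\omega$ be a universal analytic set. Identify $2^\omega\times2^\omega$ with $2^\omega$, and apply the Main Theorem to the relation whose classes are the nonempty sets $\{a\}\times\mathbf A_a$ and the remaining singletons. Given $A=\mathbf A_a$, let $X_A=X^{(a,x)}$ for some $x\in A$. The map $x\mapsto X^{(a,x)}$ proves (i). For (ii), send $Y$ to $x$ if $Y\in\B$ and $\psi(Y)=(a,x)$, and to a fixed point outside $A$ otherwise. The Borel class of this map is bounded in terms of $\B$ and $\psi$, which do not depend on $A$.
\end{proof}

\begin{corollary}\label{C:ranks}
For all sufficiently large $\alpha<\omega_1$, there are a $\boldsymbol\Sigma^0_\alpha$-complete and a $\boldsymbol\Pi^0_\alpha$-complete isomorphism class.
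\end{corollary}
\begin{proof}
If $\alpha\geq\xi\cdot\omega$, then $\xi+\alpha=\alpha$. Take $A$ complete for the given class.
\end{proof}

\begin{corollary}
The following are equivalent.
\begin{enumerate}
\item Every isomorphism class of separable Banach spaces is Borel or complete analytic.
\item All analytic games are determined.
\end{enumerate}
\end{corollary}
\begin{proof}
By work of Wadge, Martin and Harrington, (ii) holds if and only if every non-Borel analytic set is complete (see~\cite{Har} and~\cite[26.C]{Ke}). Completeness may be taken with respect to Borel reductions~\cite{Ke97}. Now apply Theorem~\ref{T:class}.
\end{proof}

\subsection{Scott rank}

We use the dynamic game of~\cite[Section 4.1]{HP} for linear isomorphism, with clock $\alpha$ and precision $\varepsilon$. It is shown there that the winner does not change if the players are restricted to dense sets. It is also shown that player II wins for all countable $\alpha$ if and only if she wins for all $\alpha$, if and only if there is a linear $e^\varepsilon$-bi-Lipschitz bijection.

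\begin{definition}
Let $\SR(X)$ be the least $\alpha$ such that $Y\cong X$ whenever $Y$ is separable and II wins the game between $X$ and $Y$ with clock $\alpha$ and some precision.
\end{definition}

Thus $\SR(X)\leq\omega_1$.

\begin{lemma}\label{L:rank}
$\SR(X)$ is countable if and only if $[X]$ is Borel. In that case the Borel rank of $[X]$ is bounded in terms of $\SR(X)$.
\end{lemma}
\begin{proof}
We may restrict the precision to integers, the vectors played to countable dense sets, and the real numbers played by I to rationals. For countable $\alpha$, let $G_{\alpha,k}$ be the set of $Y$ for which II wins with clock $\alpha$ and precision $k$. By induction on the clock, over all positions, this set is Borel, of rank bounded in terms of $\alpha$. If $\alpha=\SR(X)$, then $[X]=\bigcup_kG_{\alpha,k}$.

Suppose that $[X]$ is Borel and $\SR(X)=\omega_1$. Consider the countable linear orders for which II wins the game clocked by that order, at some precision, against some $Y\not\cong X$. They form an analytic set containing all well-orders, so one of them is ill-founded. Using a descending sequence in it as a private clock, II wins against the corresponding $Y$ with every ordinal clock. Thus $Y\cong X$, a contradiction.
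\end{proof}

\begin{corollary}
The countable values of $\SR$ on uniformly convex spaces are unbounded in $\omega_1$.
\end{corollary}
\begin{proof}
Combine Lemma~\ref{L:rank} with Corollary~\ref{C:ranks}.
\end{proof}

\begin{remark}
If $[X]$ is not Borel, then by Lemma~\ref{L:rank} there is one integer precision $\varepsilon$ at which I needs arbitrarily large countable clocks. So the $\varepsilon$-Scott rank of $X$ in the sense of~\cite{HP} is $\omega_1$. This answers the question asked there, although for that purpose the known non-Borel classes already suffice.
\end{remark}

\subsection{Scott sentences}

By a \emph{countable Scott sentence} of $X$ for linear isomorphism we mean a sentence of continuous $\mathcal L_{\omega_1\omega}$ whose separable Banach space models are exactly the spaces isomorphic to $X$. As recalled in the introduction, one exists if and only if $[X]$ is Borel. Let $\mathsf L$ denote the constructible universe.

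\begin{theorem}
There is a uniformly convex space $X$, whose code belongs to $\mathsf L$ and is definable there without parameters, such that the following are equivalent.
\begin{enumerate}
\item $X$ has a countable Scott sentence for linear isomorphism.
\item $\SR(X)<\omega_1$.
\item $\omega_1^{\mathsf L}$ is countable.
\end{enumerate}
In particular, if ZFC is consistent, then it does not decide whether $[X]$ is Borel.
\end{theorem}
\begin{proof}
Let $A$ be the complement of the largest $\Pi^1_1$ subset of $2^\omega$ without a perfect subset. That set has cardinality $|\omega_1^{\mathsf L}|$~\cite{Ke75}. So $A$ is Borel if and only if $\omega_1^{\mathsf L}$ is countable.

Apply the Main Theorem in $\mathsf L$ to the relation whose only nontrivial class is $A$. Take the $<_{\mathsf L}$-least tuple consisting of codes for $y\mapsto X^y$, $\B$ and $\psi$, a point $y\in A$, and a uniformly convex space $X\cong X^y$. The conclusions of the Main Theorem are $\Pi^1_2$ statements about these codes, so they hold in the universe by Shoenfield absoluteness. Hence $[X]$ is Borel if and only if $A$ is. With Lemma~\ref{L:rank} this gives the equivalence. Finally, (iii) fails in $\mathsf L$ and holds after collapsing $\omega_1^{\mathsf L}$.
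\end{proof}

\end{document}
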